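\documentclass{amsart}
\usepackage{amsmath,amssymb,array}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{exmp}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf F}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\newcommand{\wC}{\widetilde C}
\newcommand{\chit}{\chi^{(2)}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Euler characteristics of buildings and cusp forms of Steinberg type}
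\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 11F72, 20G30, 20E42}
\keywords{Cuspidal representation, Steinberg representation, function field, building, Euler characteristic, Lefschetz function}

\begin{document}

\begin{abstract}
For every split, almost simple, simply connected group over a function field, we count the cuspidal representations that are Steinberg at a nonempty set of places and unramified elsewhere. The count is a Lefschetz function of the degree of the constant field extension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$ with function field $k$. Let $S$ be a nonempty finite set of closed points, and put $U=C\setminus S$. Let $G$ be a split, almost simple, simply connected group of rank $l$ over $\F_q$. The \emph{number of cusp forms of Steinberg type} is
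\begin{equation}\label{eq:N}
  N(G,U)=\sum_\pi m(\pi).
\end{equation}
Here $m(\pi)$ is the multiplicity in the cuspidal spectrum of $G$ over $k$. The sum is over those $\pi$ for which $\pi_v$ is the Steinberg representation when $v\in S$ and has a nonzero $G(\cO_v)$-fixed vector when $v\notin S$.

Write $U_m$ for the base change of $U$ to $\F_{q^m}$. A function of $m\ge1$ is a \emph{Lefschetz function} if it has the form $\sum_jn_j\beta_j^m$, a finite sum with integers $n_j$ and complex numbers $\beta_j$. Deligne \cite{De} conjectured that the number of irreducible $\ell$-adic local systems with given rank and local monodromy fixed by the $m$th power of Frobenius is a Lefschetz function. By the Langlands correspondence this is a statement about cusp forms on $\mathrm{GL}_n$. For principal unipotent monodromy, its counterpart for $G$ says that $N(G,U_m)$ is a Lefschetz function. The closest earlier results known to us are these:
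\begin{enumerate}
\item For $\mathrm{GL}_n$ without ramification, the Lefschetz property is due to Drinfeld \cite{Dr} when $n=2$ and to Yu \cite{Yu1} in general. Yu \cite{Yu2} has also treated generic tame ramification for reductive groups. That condition excludes the Steinberg representation.
\item For $\mathrm{GL}_n$ with Steinberg components at two or more places, it is the theorem of Deligne and Flicker \cite{DF}. Flicker \cite{Fl} dealt with one place when $n=2$.
\item For general $G$, Gross \cite{Gr2} expressed counts such as \eqref{eq:N} through special values of $L$-functions, assuming a conjectural form of the trace formula. Under this assumption Fukayama \cite{Fu} studied the resulting sum for $|S|\ge2$. He conjectured that it is a Lefschetz function and confirmed this for certain special linear and symplectic groups.
\end{enumerate}

We prove both the predicted formula and the Lefschetz property. The proofs are unconditional and apply to every $G$, in every characteristic, and also when $S$ is a single place.

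The zeta function of $U$ is
\[
  Z_U(z)=\frac{P_U(z)}{1-qz},\qquad P_U(z)=\prod_{1\le j\le r}(1-\alpha_jz),\qquad r=2g-1+\deg S .
\]
Let $H$ be a connected reductive group over $\F_q$. Choose basic invariants of its Weyl group, of degrees $d_i$, that are eigenvectors for the automorphism $\theta$ by which Frobenius acts on the based root datum. Let $\eps_i$ be the eigenvalues. Thus $|H(\F_q)|=q^{n_H}\prod_i(q^{d_i}-\eps_i)$, where $n_H$ is the number of positive roots.

\begin{defn}\label{defn:sigma}
The \emph{$L$-value} of $H$ \cite{Gr1} and the \emph{semisimple class sum} of a split connected reductive group $M$ with simply connected derived group are
\[
  L(H,U)=\prod_iZ_U(\eps_iq^{d_i-1}),\qquad \Sigma(M,U)=\sum_{[s]}L(M_s,U).
\]
The sum is over the semisimple classes of the finite group $M(\F_q)$, and $M_s$ is the centraliser of $s$, which is connected.
\end{defn}

Let $I$ be the set of simple roots of $G$, and let $M_J$, $J\subseteq I$, be the standard Levi subgroups.

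\begin{thm}\label{thm:count}
$\displaystyle 1+(-1)^{l|S|}N(G,U)=\sum_{J\subseteq I}(-1)^{|I\setminus J|}\,\Sigma(M_J,U)$. If $|S|\ge2$, the right side equals $\Sigma(G,U)$.
\end{thm}

\begin{thm}\label{thm:lef}
There are finitely many integers $n_j$ and complex numbers $\beta_j$ such that
\[
  N(G,U_m)=\sum_jn_j\beta_j^m\qquad\text{for all }m\ge1.
\]
Each $\beta_j$ is a root of unity times a monomial in $q,\alpha_1,\dots,\alpha_r$.
\end{thm}

In particular the generating function $\exp\big(\sum_mN(G,U_m)x^m/m\big)$ is rational. For the projective line minus three rational points and $q\equiv1\bmod6$, the first instances are
\[
  N(\mathrm{SL}_2,U)=1,\qquad N(G_2,U)=q^4-2q^3+2q^2-q-1 .
\]

\begin{cor}\label{cor:asym}
If $2g-2+\deg S\ge2$, then $N(G,U_m)=|Z(G)(\F_{q^m})|\,q^{mD}\big(1+O(q^{-m})\big)$, where $D=(g-1)\dim G+n_G\deg S$.
\end{cor}

The method comes from M\o ller's computation of the equivariant Euler characteristics of unitary buildings \cite[\S5, \S6.1]{Mo}. He expands an Euler characteristic over conjugacy classes. The classes that are not semisimple drop out, because their fixed points in the building are contractible. What remains is then written as a signed average over the Weyl group. We take the same steps with the Tits building of the infinite group $G(k)$, and the classes that survive are indexed by those of $G(\F_q)$. The vanishing result replaces the missing trace formula. The Weyl group average turns out to be the trace of an operator of Dwork's type \cite{Dw}, and this gives the Lefschetz property. Two deep theorems are quoted: Harder's on the cohomology of $S$-arithmetic groups, and that of Gaitsgory and Lurie on Tamagawa numbers. We make no claim about local systems for the dual group.

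Section~\ref{sec:buildings} compares the Tits building with a cocompact piece of a product of Bruhat--Tits buildings. Section~\ref{sec:mass} proves a mass formula for bundles on $U$. Section~\ref{sec:ss} contains the vanishing result (Lemma~\ref{lemma:contr}) and the expansion over semisimple classes (Proposition~\ref{prop:e}). Theorem~\ref{thm:count} is proved in Section~\ref{sec:proof1}. Section~\ref{sec:adams} introduces the Weyl group sums, and Section~\ref{sec:proof2} proves Theorem~\ref{thm:lef} and Corollary~\ref{cor:asym} and works out examples.

We use this notation throughout:

\medskip
\begin{tabular}{c|l}
$p$ & the characteristic of $\F_q$\\
$k_v$, $\cO_v$ & the completion of $k$ at $v$ and its ring of integers\\
$\A$, $\A^S$ & the adeles of $k$, and the adeles away from $S$\\
$a(H)$ & the dimension of the maximal split central torus of $H$\\
$Y^\gamma$ & the fixed points of $\gamma$ in $Y$\\
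$\wC(\Delta)$ & the augmented chain complex over $\C$, with a simplex $\tau$ in degree $|\tau|$\\
$|\tau|$ & the number of vertices of $\tau$, so that $|\emptyset|=0$
\end{tabular}

\section{The group $G(k)$ and its buildings}\label{sec:buildings}

In Sections~\ref{sec:buildings}, \ref{sec:ss} and \ref{sec:adams} we allow $G$ to be any split connected reductive group of rank $l$ with simply connected derived group. Fix a split maximal torus $T$ with character group $X$ and Weyl group $W$. Give $\fa=X_*(T)\otimes\R$ a $W$-invariant inner product. Write $\fa=\fa_0\oplus\fz$, where $\fa_0$ is spanned by the coroots and $\fz$ is central. Let $\Delta$ be the Tits building of $G$ over $k$. The cone $V$ over $\Delta$ is a complete CAT(0) space with apartments $\delta\fa_0$, $\delta\in G(k)$. We identify the vertices of $\Delta$ with unit vectors of $V$.

Since $H^1(k,G)=1$ \cite{Ha2}, the groupoid of $G$-bundles on $U$ is the action groupoid of $G(k)$ on the set
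\[
  \cX=\cX_G=G(\A^S)\Big/\prod_{v\notin S}G(\cO_v).
\]

This section follows the approach to reduction theory of Grayson \cite{Gra} and Behrend \cite{Be}, but keeps track of fixed points. Let $\cB_v$ be the extended Bruhat--Tits building of $G(k_v)$. Its standard apartment is $\fa$, with origin $o_v$ fixed by $G(\cO_v)$. A point of $\cX\times\prod_{v\in S}\cB_v$ is a family $y=(y_v)$ indexed by all places, where $y_v\in G(k_v)o_v$ for $v\notin S$ and $y_v=o_v$ for almost all $v$. For $\lambda\in\fa$ put
\[
  b_\lambda(y_v)=\lim_{t\to\infty}\frac{d(y_v,o_v+t\lambda)^2-t^2|\lambda|^2}{2t},\qquad
  h(y,\lambda)=-\sum_v\deg(v)\,b_\lambda(y_v).
\]
The function $b_\lambda$ is $|\lambda|$ times a Busemann function, so it is convex and Lipschitz in $y_v$. It is convex in $\lambda$ by the CAT(0) inequality. Moreover $-b_\lambda(y_v)$ is the inner product of $\lambda$ with the retraction of $y_v$ to $\fa$ from any Weyl chamber containing $\lambda$. So it is affine in $y_v$ on each facet and linear in $\lambda$ on each Weyl chamber.

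Let $Y$ be the set of $y$ with $h(y,\lambda)=0$ for all $\lambda\in\fz$. Its components are indexed by $\cX$, and each is a nonempty closed convex subset of $\prod_{v\in S}\cB_v$. The group $G(k)$ acts on $Y$ with finite stabilisers.

By the product formula, $h(\cdot,\lambda)$ is invariant under the $k$-points of the parabolic subgroup $P_\lambda$. Also $h(ny,n\lambda)=h(y,\lambda)$ for $n\in N_G(T)(\F_q)$. Therefore $h$ extends uniquely to a $G(k)$-invariant function on $Y\times V$. Fix a regular vector $\rho\in\fa_0$. Let $\|\cdot\|$ be the $G(k)$-invariant function on $V$ with $\|\lambda\|=\max_w(w\lambda,\rho)$ for $\lambda\in\fa_0$. It is convex, linear on chambers, and positive away from $0$. Put
\[
  f(y,\xi)=h(y,\xi)-\|\xi\|\qquad(y\in Y,\ \xi\in V).
\]
Both $h$ and $f$ are concave in each variable.

\begin{defn}
For a simplex $\tau$ of $\Delta$, let $Y_\tau$ be the set of $y\in Y$ with $f(y,\xi)\ge0$ for all vertices $\xi$ of $\tau$. In particular $Y_\emptyset=Y$. Put $\partial=\bigcup_{\tau\ne\emptyset}Y_\tau$, and for $y\in Y$ let $\Delta_y$ be the subcomplex $\{\tau\mid y\in Y_\tau\}$.
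\end{defn}

Each $Y_\tau$ meets each component of $Y$ in a closed convex set. This set is nonempty, as one sees by moving some $y_v$, $v\in S$, far towards the interior of a chamber containing $\tau$.

Suppose that $y_v\in G(k_v)o_v$ for all $v$. Then $y$ defines a $G$-bundle on $C$, and for a vertex $\xi$ the number $h(y,\xi)$ is the normalised degree of the corresponding parabolic reduction. Reduction theory \cite{Ha1} gives two finiteness statements. A bundle has finitely many such reductions of degree above a given bound. There are finitely many bundles of bounded degree all of whose reductions have degree below a given bound. Every point of $\cB_v$ is within a fixed distance of $G(k_v)o_v$. It follows that the family $(Y_\tau)$ is locally finite and that $Y\setminus\partial$ is relatively compact modulo $G(k)$.

Give $\prod_{v\in S}\cB_v$ an invariant polyhedral structure, using lattice cubes in the central directions. Intersect with $Y$, cut along the sets $f(\cdot,\xi)=0$ for all vertices $\xi$, and subdivide barycentrically. Then $Y$ is a simplicial $G(k)$-complex with these properties:
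\begin{itemize}
\item the stabiliser of a simplex fixes it pointwise;
\item every $Y_\tau$ is a subcomplex;
\item there are finitely many orbits of simplices not contained in $\partial$.
\end{itemize}

\begin{lemma}\label{lemma:unstable}
Let $\gamma\in G(k)$ have finite order and fix $y\in\partial$. Then $\Delta_y^\gamma$ is contractible.
\end{lemma}
\begin{proof}
Let $K=\{\xi\in V\setminus\{0\}\mid f(y,\xi)\ge0\}$. On $K$ we have $h(y,\xi)\ge\|\xi\|>0$. By concavity, $f\ge0$ and $h>0$ along any segment with endpoints in $K$. As $h(y,0)=0$, the segment stays in $K$. So $K$ is convex.

Since $y\in\partial$, there is a point $\xi_0\in K$. The set $\{\xi\mid f(y,\xi)\ge0,\ h(y,\xi)\ge h(y,\xi_0)\}$ is a nonempty, closed, convex, $\gamma$-invariant subset of $K$. It therefore contains a fixed point. Thus $K^\gamma$ is nonempty and convex, and hence contractible.

Write $\xi\in K^\gamma$ as a positive combination of the vertices of a simplex. These vertices are fixed by $\gamma$, which preserves types. At least one of them lies in $\Delta_y$, because $f(y,\cdot)$ is linear on the cone over the simplex. Discarding the other vertices and normalising defines a retraction of $K^\gamma$ onto $\Delta_y^\gamma$.
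\end{proof}

\begin{prop}\label{prop:qis}
Let $\gamma\in G(k)$ have finite order. The complexes $C_*(Y^\gamma,\partial^\gamma)$ and $\C[\cX^\gamma]\otimes\wC(\Delta^\gamma)$ are quasi-isomorphic as complexes of modules for the centraliser of $\gamma$ in $G(k)$.
\end{prop}
\begin{proof}
Form the Mayer--Vietoris double complex $\bigoplus_\tau C_*(Y_\tau^\gamma)$, where $\tau$ runs over the simplices of $\Delta^\gamma$, including $\emptyset$, and is placed in degree $|\tau|$. For $x\in\cX^\gamma$, the part of $Y_\tau$ in the component $x$ is nonempty, closed, convex and $\gamma$-invariant. Its fixed set is therefore nonempty and convex. So the augmentation to $\C[\cX^\gamma]\otimes\wC(\Delta^\gamma)$ is a quasi-isomorphism.

The double complex also maps onto $C_*(Y^\gamma,\partial^\gamma)$. Filter the kernel by the dimension of the simplices of $Y$. The graded pieces are sums of complexes $\wC(\Delta_y^\gamma)$, with $y$ the barycentre of a simplex of $\partial^\gamma$. These are acyclic by Lemma~\ref{lemma:unstable}.
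\end{proof}

\section{$L^2$-Euler characteristics of bundles on $U$}\label{sec:mass}

Let $\Lambda$ be a countable group and $D$ a bounded complex of $\C\Lambda$-modules. Its $L^2$-Betti numbers are the von Neumann dimensions of the groups $\operatorname{Tor}_i^{\C\Lambda}(\mathcal N\Lambda,D)$. When their sum is finite, $\chit(\Lambda;D)$ denotes their alternating sum. We put $\chit(\Lambda)=\chit(\Lambda;\C)$. The following facts are in \cite{CG} and \cite[Chapters 6 and 7]{Lu}.
\begin{itemize}
\item[(L1)] $\chit(\Lambda;D)$ is invariant under quasi-isomorphism and additive in short exact sequences. The Betti numbers are additive in direct sums, and those of $\C[\Lambda/\Lambda']$ are those of the group $\Lambda'$.
\item[(L2)] $\chit(\Lambda')=|\Lambda:\Lambda'|\,\chit(\Lambda)$ for a subgroup of finite index, and $\chit(\Lambda/F)=|F|\,\chit(\Lambda)$ for a finite normal subgroup.
\item[(L3)] A group with an infinite amenable normal subgroup has all $L^2$-Betti numbers zero.
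\item[(L4)] Suppose $\Lambda$ acts without inversions and with finite stabilisers on a contractible complex of finite dimension. If $\sum_\sigma1/|\Lambda_\sigma|$, taken over the orbits of cells, is finite, then $\chit(\Lambda)=\sum_\sigma(-1)^{\dim\sigma}/|\Lambda_\sigma|$.
\end{itemize}

Let $H$ be any connected reductive group over $\F_q$, with invariants $(d_i,\eps_i)$, Weyl group $W_H$ and automorphism $\theta$. The pairs $(d_i,\eps_i)$ are permuted when each $\eps_i$ is inverted, since $\theta$ is rational and of finite order. We have $\prod_i\eps_i=\det\theta$ and $\sum_i(2d_i-1)=\dim H$. The theorem of Solomon \cite{So} gives
\begin{equation}\label{eq:solomon}
  \frac1{|W_H|}\sum_{w\in W_H}\frac{\det(1-yw\theta)}{\det(1-xw\theta)}=\prod_i\frac{1-\eps_iyx^{d_i-1}}{1-\eps_ix^{d_i}} .
\end{equation}
The case $y=0$ is Molien's formula.

\begin{prop}\label{prop:mass}
The $L^2$-Betti numbers of the groups $\Aut E$, for $E$ ranging over the isomorphism classes of $H$-bundles on $U$, have finite sum, and
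\[
  \sum_E\chit(\Aut E)=(-1)^{a(H)}L(H,U).
\]
\end{prop}

The main case of the proof is the stabilisation argument of Kottwitz \cite{Ko2} and Gross--Pollack \cite{GP}, carried out over $k$. Let $\Omega$ be the quotient of the cocharacter lattice of $H$ by the coroot lattice, and put $\theta_v=\theta^{\deg v}$. Superscripts denote invariants and subscripts denote coinvariants. Identify $\Omega$ with the stabiliser of an alcove in the extended affine Weyl group. The determinant of the linear part is a $\theta$-invariant character $\sgn\colon\Omega\to\{\pm1\}$. We quote two theorems.
\begin{itemize}
\item[(K)] $H^1(k_v,H)$ is in natural bijection with the torsion subgroup of $\Omega_{\theta_v}$. A family of local classes, almost all trivial, comes from $H^1(k,H)$ if and only if its sum in $\Omega_\theta$ is zero. This is due to Kottwitz \cite{Ko1}; see \cite{Th,BK} for function fields.
\item[(T)] If $a(H)=0$, every inner form $H'$ of $H$ over $k$ has Tamagawa number $|\Omega_\theta|/|\ker^1(k,H')|$. The simply connected case is \cite{GL}, and the reductive case is deduced from it in \cite{Ro}.
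\end{itemize}

A nonzero invariant top form on $H$ over $\F_q$ gives a Haar measure $\mu_v$ on the $k_v$-points of every inner form. Put $\mu_v^0=\mu_v/\mu_v(H(\cO_v))$.

Suppose that the connected centre of $H$ is anisotropic over $k_v$, so that $\Omega^{\theta_v}$ and $\Omega_{\theta_v}$ are finite. Let $H'$ be the form over $k_v$ given by the class of $\omega\in\Omega$. We recall its structure from \cite{KP}. It splits over an unramified extension, and Frobenius acts on the alcove of the reduced building by $\phi=\omega\theta_v$. The parahoric subgroups generate a subgroup of index $|\Omega^{\theta_v}|$ in $H'(k_v)$. A fundamental domain for this subgroup consists of the cells $\tau^\phi$, where $\tau$ is a $\phi$-stable face of the alcove, and the stabiliser of $\tau^\phi$ is a parahoric subgroup $P_\tau$. Serre's Euler--Poincar\'e measure \cite{Se1} is thus
\[
  \mu_v^{\mathrm{EP}}=\frac1{|\Omega^{\theta_v}|}\sum_\tau\frac{(-1)^{\dim\tau^\phi}}{\mu_v(P_\tau)}\;\mu_v .
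\]
The next lemma is a case of \cite[Theorem~5.5]{Gr1}. We include a proof, valid in any characteristic.

\begin{lemma}\label{lemma:EP}
$\displaystyle\mu_v^{\mathrm{EP}}=\frac{\sgn(\omega)}{|\Omega_{\theta_v}|}\prod_i\Big(1-(\eps_iq^{d_i-1})^{\deg v}\Big)\,\mu_v^0$.
\end{lemma}
\begin{proof}
Put $Q=q^{\deg v}$, and let $l$ be the rank of $H$. Let $H_\tau$ be the reductive quotient of the special fibre of $P_\tau$, with Weyl group $W_\tau$ and $n_\tau$ positive roots. Over the maximal unramified extension, the Iwahori lattice has colength $n_\tau$ in the Lie algebra of $P_\tau$ and colength $n_H$ in that of $H$. Hence
\[
  \mu_v(P_\tau)=Q^{n_\tau-n_H}\,|H_\tau(\F_Q)|\,Q^{-2n_\tau-l}.
\]
The linear part of $\phi$ preserves a positive system of $H_\tau$. The order formula and Molien's formula for $H_\tau$ therefore give
\begin{equation}\label{eq:vol}
  \frac1{\mu_v(P_\tau)}=\frac{Q^{n_H+l}\det(-\phi)}{|W_\tau|}\sum_{w\in W_\tau}\frac1{\det(1-Qw\phi)} .
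\end{equation}

The quotient of the reduced apartment by the coroot lattice is a compact torus. The group $W_H$ acts on it with the alcove as fundamental domain. The Lefschetz number of $w\phi$ on this torus is $\det_0(1-w\phi)$, the determinant on the span of the coroots. On the other hand, $W_\tau$ acts trivially on $\tau$, and $\phi$ changes the orientation of a stable face $\tau$ by $(-1)^{\dim\tau-\dim\tau^\phi}$. Computing the Lefschetz number on cellular chains, we get
\[
  \sum_\tau\frac{(-1)^{\dim\tau^\phi}}{|W_\tau|}\sum_{w\in W_\tau}\frac1{\det(1-Qw\phi)}
  =\frac1{|W_H|}\sum_{w\in W_H}\frac{\det_0(1-w\phi)}{\det(1-Qw\phi)} .
\]
The linear part of $\phi$ lies in $W_H\theta_v$. The determinant of $1-\theta_v$ on the central part is $|\Omega_{\theta_v}|/|\Omega^{\theta_v}|$. So \eqref{eq:solomon} yields
\[
  \mu_v^{\mathrm{EP}}=\frac{Q^{n_H+l}\det(-\phi)}{|\Omega_{\theta_v}|}\prod_i\frac{1-\eps_i^{\deg v}Q^{d_i-1}}{1-\eps_i^{\deg v}Q^{d_i}}\;\mu_v .
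\]
Finally, $\mu_v(H(\cO_v))=Q^{-n_H-l}\det(-\theta_v)\prod_i(1-\eps_i^{\deg v}Q^{d_i})$ and $\det(-\phi)\det(-\theta_v)=\sgn(\omega)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
Let $Z$ be the maximal central torus of $H$, let $a=a(H)$, and let $a_v\ge a$ be the split rank of $Z$ over $k_v$. By the unit theorem, $Z(U)$ has rank $\sum_{v\in S}a_v-a$. This is also the order of vanishing of $\prod_{d_i=1}P_U(\eps_iz)$ at $z=1$. If it is positive, then $L(H,U)=0$, and (L3) applies to the central subgroup $Z(U)$ of every $\Aut E$. So we assume that the rank is zero.

Suppose first that $a=0$. Then $a_v=0$ for all $v\in S$. By Lang's theorem and Hensel's lemma, the generic class $c\in H^1(k,H)$ of a bundle on $U$ is trivial at all $v\notin S$. For each such $c$, let $H_c$ be the twisted form. The bundles with generic class $c$ are indexed by the finite set $H_c(k)\backslash H_c(\A^S)/\prod_{v\notin S}H(\cO_v)$. Their automorphism groups are the corresponding lattices in $\prod_{v\in S}H_c(k_v)$. Apply (L2) and (L4) to the product of the buildings. We find that these bundles contribute the volume of $H_c(k)\backslash H_c(\A)$ for the measure $\prod_{v\in S}\mu_v^{\mathrm{EP}}\prod_{v\notin S}\mu_v^0$.

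We have $\mu_v(H(\cO_v))=\prod_i(1-(\eps_iq^{-d_i})^{\deg v})$. So $\prod_v\mu_v^0$ is the Tamagawa measure multiplied by
\[
  q^{(g-1)\dim H}\prod_iZ_C(\eps_iq^{-d_i})=\prod_iZ_C(\eps_iq^{d_i-1}),
\]
where the equality is the functional equation of the zeta function $Z_C$ of $C$. Let $\omega_v$, $v\in S$, represent the local classes of $c$. Their sum is zero in $\Omega_\theta$ by (K), so $\prod_v\sgn(\omega_v)=1$. Lemma~\ref{lemma:EP} and (T) show that the contribution of $c$ is
\[
  \frac{|\Omega_\theta|}{|\ker^1(k,H_c)|}\cdot\frac{L(H,U)}{\prod_{v\in S}|\Omega_{\theta_v}|}.
\]
By twisting, exactly $|\ker^1(k,H_c)|$ global classes have the same local classes as $c$. The maps $\Omega_{\theta_v}\to\Omega_\theta$ are onto, so by (K) there are $\prod_{v\in S}|\Omega_{\theta_v}|/|\Omega_\theta|$ possible families of local classes. The total is $L(H,U)$.

Now suppose that $a>0$. Then $S=\{v\}$ and $a_v=a$. Let $A\cong\mathbf G_m^a$ be the maximal split central torus. The previous case applies to $H/A$. As $S$ is a single place, $\operatorname{Br}(U)=0$, so every $H/A$-bundle $\bar E$ lifts to $H$. Its lifts form a torsor under $\operatorname{Pic}(U)^a$, a group of order $P_U(1)^a$. The orbits of $\Aut\bar E$ on the lifts are the $H$-bundles $E$ over $\bar E$, with stabilisers $(\Aut E)/A(\F_q)$. By (L2), these bundles contribute
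\[
  \Big(\frac{P_U(1)}{q-1}\Big)^a\chit(\Aut\bar E)=(-Z_U(1))^a\,\chit(\Aut\bar E).
\]
Since $L(H,U)=Z_U(1)^aL(H/A,U)$, the proposition follows.
\end{proof}

\section{Semisimple classes of $G(k)$}\label{sec:ss}

By Proposition~\ref{prop:qis} with $\gamma=1$, the homology of $G(k)$ with coefficients in $\C[\cX]\otimes\wC(\Delta)$ is that of the pair $G(k)\backslash(Y,\partial)$. It is therefore finite dimensional. Its Euler characteristic is
\begin{equation}\label{eq:e}
  e(G)=\sum_\sigma(-1)^{\dim\sigma},
\end{equation}
where $\sigma$ runs over the orbits of simplices of $Y$ not contained in $\partial$. We shall expand $e(G)$ over conjugacy classes, in the manner of Brown \cite{Br}.

The first lemma is the analogue over $k$ of the vanishing lemma in \cite[\S5]{Mo}. The geodesic contraction in its proof is that of Serre \cite{Se2}.

\begin{lemma}\label{lemma:contr}
If $\gamma\in G(k)$ has finite order divisible by $p$, then $\Delta^\gamma$ is contractible.
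\end{lemma}
\begin{proof}
The $p$-part $u$ of $\gamma$ is a nontrivial unipotent element of the derived group. That group is simply connected and $[k:k^p]=p$. By a theorem of Gille \cite{Gi}, $u$ therefore lies in the unipotent radical of a parabolic $k$-subgroup. By Borel and Tits \cite{BT}, such a subgroup $P$ can then be chosen to contain the centraliser of $u$, and hence $\gamma$.

Let $\xi\in\Delta^\gamma$ be the barycentre of the simplex $P$. A parabolic subgroup opposite to $P$ meets the unipotent radical of $P$ trivially, so it does not contain $u$. Thus no point of $\Delta^\gamma$ is opposite to $\xi$. Each point of $\Delta^\gamma$ is joined to $\xi$ by a unique shortest geodesic, which is fixed by $\gamma$. These geodesics contract $\Delta^\gamma$.
\end{proof}

\begin{lemma}\label{lemma:classes}
The groupoid of pairs $(E,\gamma)$, where $E$ is a $G$-bundle on $U$ and $\gamma$ is an automorphism of order prime to $p$, is the disjoint union of the groupoids of $G_s$-bundles on $U$. Here $[s]$ runs over the semisimple classes of $G(\F_q)$.
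\end{lemma}
\begin{proof}
For $n$ prime to $p$, the variety of solutions of $\gamma^n=1$ in $G$ is a finite disjoint union of closed conjugacy classes. As $U$ is reduced and geometrically connected, $\gamma$ takes its values in one Frobenius-stable class. Centralisers of semisimple elements are smooth and connected \cite{St1}. By Lang's theorem, the class is therefore $G/G_s$ for some $s\in G(\F_q)$, which is unique up to $G(\F_q)$-conjugacy. A section of $E\times^G(G/G_s)$ is the same as a reduction of $E$ to $G_s$.
\end{proof}

If $\gamma$ lies over the class $[s]$, its centraliser $G_\gamma$ is an inner form of $G_s$ over $k$. Hence $a(G_\gamma)=a(G_s)$.

\begin{lemma}\label{lemma:ssterm}
If $\gamma\in G(k)$ has finite order prime to $p$ and $\Lambda=G_\gamma(k)$, then
\[
  \chit\big(\Lambda;\C[\cX^\gamma]\otimes\wC(\Delta^\gamma)\big)=(-1)^{a(G_\gamma)-a(G)}\sum_{x\in\Lambda\backslash\cX^\gamma}\chit(\Lambda_x).
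\]
\end{lemma}
\begin{proof}
The Betti numbers occurring on the right have finite sum, by Lemma~\ref{lemma:classes} and Proposition~\ref{prop:mass}. Let $\Delta'\subseteq\Delta^\gamma$ be the subcomplex of parabolic subgroups that contain $G_\gamma$.

Let $P$ be a simplex of $\Delta^\gamma$ outside $\Delta'$, and let $x\in\cX^\gamma$. Then $P\cap G_\gamma$ is a proper parabolic $k$-subgroup of $G_\gamma$. Its unipotent radical $R$ is nontrivial and $k$-split. The stabiliser $R(k)_x$ is infinite because $S\ne\emptyset$. It is locally finite, and it is normal in the stabiliser of $(x,P)$ in $\Lambda$. By (L1) and (L3), we may therefore replace $\Delta^\gamma$ by $\Delta'$.

The group $G_\gamma$ is reductive and contains a maximal $k$-torus of $G$. If $P\supseteq G_\gamma$, the Levi subgroup of $P$ containing this torus is defined over $k$ and contains $G_\gamma$. So the members of $\Delta'$ are the groups $P_\lambda$, where $\lambda$ is a cocharacter of the maximal split central torus of $G_\gamma$. They triangulate a sphere of dimension $a(G_\gamma)-a(G)-1$ on which $\Lambda$ acts trivially. Hence $\sum_{\tau\in\Delta'}(-1)^{|\tau|}=(-1)^{a(G_\gamma)-a(G)}$, where the empty simplex is included. Now use (L1).
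\end{proof}

\begin{prop}\label{prop:e}
$e(G)=(-1)^{a(G)}\Sigma(G,U)$.
\end{prop}
\begin{proof}
In \eqref{eq:e}, multiply the term of $\sigma$ by $1=\sum_{[\gamma]}1/|C(\gamma)|$, the class equation of its finite stabiliser. Collect the terms according to the class of $\gamma$ in $G(k)$, and write $\Lambda(\gamma)$ for the centraliser of $\gamma$ in $G(k)$. This gives the finite sum
\[
  e(G)=\sum_{[\gamma]}\ \sum_\sigma\frac{(-1)^{\dim\sigma}}{|\Lambda(\gamma)_\sigma|}
  =\sum_{[\gamma]}\chit\big(\Lambda(\gamma);C_*(Y^\gamma,\partial^\gamma)\big).
\]
Here $[\gamma]$ runs over the classes of finite order, and $\sigma$ over the $\Lambda(\gamma)$-orbits of simplices of $Y^\gamma$ not contained in $\partial$.

By Proposition~\ref{prop:qis}, the coefficients may be replaced by $\C[\cX^\gamma]\otimes\wC(\Delta^\gamma)$. This complex is acyclic when $p$ divides the order of $\gamma$, by Lemma~\ref{lemma:contr}. The remaining terms are given by Lemma~\ref{lemma:ssterm}. The $G(k)$-orbits of pairs $(x,\gamma)$ with $\gamma x=x$ are the isomorphism classes of pairs $(E,\gamma)$. So Lemma~\ref{lemma:classes} gives
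\[
  e(G)=\sum_{[s]}(-1)^{a(G_s)-a(G)}\sum_E\chit(\Aut E),
\]
where $E$ runs over the $G_s$-bundles on $U$. Proposition~\ref{prop:mass} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:proof1}

Let $G$ again be almost simple, and put $\Gamma=G(\cO(U))$. Harder's theorem \cite{Ha3} says that $H^i(\Gamma;\C)=0$ unless $i=0$ or $i=l|S|$. It also says that $\dim H^{l|S|}(\Gamma;\C)$ is the multiplicity of the Steinberg representation of $\prod_{v\in S}G(k_v)$ in the cusp forms for $\Gamma$. By strong approximation $G(k)$ is transitive on $\cX$, and this multiplicity is $N(G,U)$. Thus
\begin{equation}\label{eq:harder}
  \chi\big(H_*(G(k);\C[\cX])\big)=1+(-1)^{l|S|}N(G,U).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Each $M_J$ has simply connected derived group, so Proposition~\ref{prop:e} applies to it. Put $\mathcal H_J=H_*(M_J(k);\C[\cX_{M_J}])$.

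Let $P$ be a standard parabolic subgroup of $M_J$ with Levi subgroup $M_{J'}$ and unipotent radical $R$. The group $R(k)$ is locally finite, so it has no higher homology with coefficients in a $\C R(k)$-module. By the Iwasawa decomposition and the density of $R(k)$ in $R(\A^S)$, we have $R(k)\backslash\cX_{M_J}=\cX_{M_{J'}}$. Hence $H_*(P(k);\C[\cX_{M_J}])=\mathcal H_{J'}$.

The augmented chain complex of the building of $M_J$ is the sum of the modules $\C[M_J(k)/P(k)]$, $J'\subseteq J$, placed in degrees $|J\setminus J'|$. Shapiro's lemma and induction on $|J|$ now show that every $\mathcal H_J$ is finite dimensional, and that
\[
  e(M_J)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\chi(\mathcal H_{J'}).
\]
M\"obius inversion and Proposition~\ref{prop:e} give
\[
  \chi(\mathcal H_I)=\sum_{J\subseteq I}e(M_J)=\sum_{J\subseteq I}(-1)^{|I\setminus J|}\Sigma(M_J,U).
\]
With \eqref{eq:harder} this is the formula of the theorem.

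If $|S|\ge2$ then $P_U(1)=0$, so $L(H,U)=0$ whenever $a(H)>0$. This applies to every centraliser in $M_J$ for $J\ne I$.
\end{proof}

\section{Adams operations and Weyl group sums}\label{sec:adams}

The terms of $\Sigma(G,U)$ have denominators $\prod_i(1-\eps_iq^{d_i})$. We must show that these cancel, and do so compatibly with base change. The key observation is that they are the denominators of a fixed point formula for the $q$th power map on $\bT/W$, where $\bT=\operatorname{Hom}(X,\C^\times)$.

Let $\C[X]$ be the ring of regular functions on $\bT$, with basis $e^\nu$, $\nu\in X$. Since the derived group is simply connected, $\C[X]^W$ is a polynomial ring in generators $x_1,\dots,x_l$, with $a(G)$ of the generators inverted \cite{St2}. The Adams operation $\psi_q(e^\nu)=e^{q\nu}$ preserves $\C[X]^W$. Define the matrix
\[
  D_q=\frac1q\Big(\frac{\partial\,\psi_q(x_i)}{\partial x_j}\Big)_{i,j}
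\]
over $\C[X]^W$. The chain rule gives
\begin{equation}\label{eq:chain}
  D_{q^m}=\psi_q^{m-1}(D_q)\cdots\psi_q(D_q)\,D_q .
\end{equation}

For $w\in W$ let $\bT_w(q)=\{t\in\bT\mid t^q=w^{-1}t\}$. This group has character group $X/(q-w)X$. Its order is $\det(q-w)$, which is prime to $p$.

Fix an embedding $\overline\F_q^{\,\times}\to\C^\times$. The semisimple classes $[s]$ of $G(\F_q)$ then correspond bijectively to the $W$-orbits in $\bigcup_w\bT_w(q)$ \cite[\S3.7]{Ca}. Let $t_s$ be a point of the orbit. Its stabiliser $W_s$ is the Weyl group of $G_s$. The elements $w$ with $t_s\in\bT_w(q)$ form a coset of $W_s$. This coset acts on the basic invariants of $W_s$ with the eigenvalues $\eps_i$ of $G_s$.

\begin{lemma}\label{lemma:eigen}
The eigenvalues of $D_q(t_s)$ are the numbers $\eps_iq^{d_i-1}$ attached to $G_s$.
\end{lemma}
\begin{proof}
The matrix $qD_q(t_s)$ is the derivative of the $q$th power map of $\bT/W$ at the fixed point $Wt_s$. The map $z\mapsto t_s\exp z$ identifies a neighbourhood of this point with a neighbourhood of $0$ in $\operatorname{Lie}(\bT)/W_s$. If $t_s\in\bT_w(q)$, then $(t_s\exp z)^q=w^{-1}(t_s\exp(qwz))$. So the power map becomes $z\mapsto qwz$. In the coordinates given by the basic invariants of $W_s$, it is diagonal with entries $\eps_iq^{d_i}$.
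\end{proof}

\begin{lemma}\label{lemma:weyl}
For $\varphi\in\C[X]^W$,
\[
  \sum_{[s]}\frac{\varphi(t_s)}{\prod_i(1-\eps_iq^{d_i})}=\frac{(-1)^l}{|W|}\sum_{w\in W}\frac{\det(w)}{|\bT_w(q)|}\sum_{t\in\bT_w(q)}\varphi(t).
\]
\end{lemma}
\begin{proof}
We have $\det(1-qw)=(-1)^l\det(w)\,|\bT_w(q)|$. So the right side is $|W|^{-1}\sum_{(t,w)}\varphi(t)/\det(1-qw)$, taken over the pairs with $t\in\bT_w(q)$. The orbit of $t_s$ has $|W:W_s|$ points. For each of them, sum over the coset of $W_s$ by Molien's formula.
\end{proof}

The next lemma is an equivariant form of the trace formula of Dwork \cite{Dw}.

\begin{lemma}\label{lemma:dwork}
Let $A$ be an $n\times n$ matrix over $\C[X]^W$, and put $A_m=\psi_q^{m-1}(A)\cdots\psi_q(A)A$. There is an endomorphism $\Phi$ of a finite dimensional vector space such that, for all $m\ge1$,
\[
  \tr\Phi^m=\frac1{|W|}\sum_{w\in W}\frac{\det(w)}{|\bT_w(q^m)|}\sum_{t\in\bT_w(q^m)}\tr A_m(t).
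\]
\end{lemma}
\begin{proof}
Define $\Theta$ on $\C[X]$ by $\Theta(e^{q\nu})=e^\nu$, and $\Theta(e^\nu)=0$ if $\nu\notin qX$. Then $\Theta(\psi_q(b)b')=b\,\Theta(b')$. Hence the operator $\Theta A$ on $\C[X]^n$ satisfies $(\Theta A)^m=\Theta^mA_m$. It commutes with $W$.

Choose a $W$-invariant norm on $X\otimes\R$. Choose $c$ so that all exponents in the entries of $A$ have norm at most $(q-1)c$. Let $B\subset\C[X]$ be the span of the $e^\nu$ with $|\nu|\le c$. Then $B^n$ is stable under $\Theta A$ and under $W$. Let $\Phi$ be the restriction of $\Theta A$ to the sign-isotypic part of $B^n$, so that
\[
  \tr\Phi^m=\frac1{|W|}\sum_w\det(w)\tr(\Theta^mA_mw\mid B^n).
\]

The trace on the right is the sum, over $|\nu|\le c$, of the coefficients of $e^{q^m\nu-w\nu}$ in $\tr A_m$. The exponents in $\tr A_m$ have norm at most $(q^m-1)c$, while $|q^m\nu-w\nu|\ge(q^m-1)|\nu|$. So the sum may be extended to all $\nu\in X$. It is then the sum of the coefficients of $\tr A_m$ at the points of $(q^m-w)X$. By orthogonality of characters, this is the average of $\tr A_m$ over $\bT_w(q^m)$.
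\end{proof}

\begin{prop}\label{prop:lef}
The function $m\mapsto\Sigma(G,U_m)$ is a Lefschetz function. Each $\beta_j$ occurring in it is a root of unity times a monomial in $q,\alpha_1,\dots,\alpha_r$.
\end{prop}
\begin{proof}
For $\kappa=(\kappa_1,\dots,\kappa_r)$ with $0\le\kappa_j\le l$, put
\[
  A^\kappa(q)=\bigotimes_{1\le j\le r}\wedge^{\kappa_j}D_q,\qquad
  c_\kappa(q)=\sum_{[s]}\frac{\tr A^\kappa(q)(t_s)}{\prod_i(1-\eps_iq^{d_i})}.
\]
By Lemma~\ref{lemma:eigen}, $\prod_iP_U(\eps_iq^{d_i-1})=\prod_j\det(1-\alpha_jD_q(t_s))$. Base change to $\F_{q^m}$ raises each $\alpha_j$ to the $m$th power. Hence
\[
  \Sigma(G,U_m)=\sum_\kappa c_\kappa(q^m)\prod_j(-\alpha_j^m)^{\kappa_j}.
\]
By \eqref{eq:chain}, the matrix $A_m$ attached to $A=A^\kappa(q)$ is $A^\kappa(q^m)$. Lemmas~\ref{lemma:weyl} and \ref{lemma:dwork} give $c_\kappa(q^m)=(-1)^l\tr\Phi^m$. This is a Lefschetz function, say $\sum_\beta n_\beta\beta^m$ with distinct nonzero $\beta$.

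It remains to show that each $\beta$ with $n_\beta\ne0$ is \emph{admissible}, meaning a root of unity times $q^b$ with $b\ge0$. If $t\in\bT_w(q^m)$, then $w$ normalises the stabiliser of $t$. The pairs $(d_i,\eps_i)$ depend only on $w$ and this stabiliser. Let $W'\le W$ be normalised by $w$. The number of $t\in\bT_w(q^m)$ fixed by $W'$ is a product of two factors. The first is the determinant of $q^m-w$ on the identity component of $\bT^{W'}$. The second is the number of solutions of $t^{q^m}=w^{-1}t$ in the group of components, which is eventually periodic in $m$. By M\"obius inversion over $W'$, the number of $t$ with a given stabiliser is a polynomial in $q^m$ with eventually periodic coefficients.

Clear the denominators in $c_\kappa(q^m)$. We obtain a polynomial $F$ with $F(0)=1$ such that, for large $m$, the function $F(q^m)\sum_\beta n_\beta\beta^m$ is a linear combination of $m$th powers of admissible numbers. Suppose that $n_\beta\neq0$ for some inadmissible $\beta$, and take one with $|\beta|$ minimal. The numbers $\beta/q^b$, $b\ge1$, are smaller and also inadmissible. So the coefficient of $\beta^m$ in the product is $F(0)n_\beta\ne0$. This contradicts the linear independence of exponential functions.
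\end{proof}

\section{Proofs of Theorem~\ref{thm:lef} and Corollary~\ref{cor:asym}}\label{sec:proof2}

Let $S_m$ be the set of closed points of $C\otimes\F_{q^m}$ above $S$.

\begin{proof}[Proof of Theorem~\ref{thm:lef}]
Theorem~\ref{thm:count} over $\F_{q^m}$ reads
\[
  N(G,U_m)=(-1)^{l|S_m|}\Big(-1+\sum_{J\subseteq I}(-1)^{|I\setminus J|}\Sigma(M_J,U_m)\Big).
\]
Let $\eta$ be the sign of Frobenius as a permutation of the geometric points of $S$. Then $(-1)^{|S_m|}=(-1)^{\deg S}\eta^m$. Apply Proposition~\ref{prop:lef} to each $M_J$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asym}]
Put $n=2g-2+\deg S$, so that $D=(g-1)l+n\,n_G\ge1$. Of the $\alpha_j$, exactly $2g$ have absolute value $q^{1/2}$, and the others are roots of unity. Each central class of $G$ contributes
\[
  L(G,U_m)=(-1)^{l|S_m|}q^{mD}\big(1+O(q^{-m})\big).
\]

Every other term in Theorem~\ref{thm:count} belongs to a proper subgroup $H$ of rank $l$. Since $\sum_i(d_i-1)=n_H$, we have $L(H,U_m)=O(q^{m((g-1)l+n\,n_H)})$. There are finitely many types of $H$, and each occurs for $O(q^{mz})$ classes, where $z=\dim Z(H)$. The roots of $G$ span a space of dimension $l$ and those of $H$ a space of dimension $l-z$. So $n_G-n_H\ge\max(z,1)$. As $n\ge2$, it follows that $n(n_G-n_H)\ge z+1$. All these terms together are therefore $O(q^{m(D-1)})$.
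\end{proof}

\subsection{Examples}

\begin{exmp}
Let $G=\mathrm{SL}_2$ and $\delta=\gcd(2,q-1)$. There are $\delta$ central classes, $(q-1-\delta)/2$ classes with a split torus as centraliser, and $(q+1-\delta)/2$ classes with a nonsplit torus. Also $\Sigma(T,U)=-P_U(1)$. Divide with remainder, $P_U(z)=(z^2-1)B(z)+b_1z+b_0$. Theorem~\ref{thm:count} becomes
\[
  1+(-1)^{|S|}N(\mathrm{SL}_2,U)=b_0-\delta B(q).
\]
For the projective line minus one or two rational points, this gives $N=0$. For three rational points it gives $N=1$ if $q$ is odd and $N=0$ if $q$ is even. For four it gives $N=2q-3$ if $q$ is odd and $N=q$ if $q$ is even.
\end{exmp}

\begin{exmp}
Let $G=G_2$ and $q\equiv1\bmod6$. Let $U$ be the projective line minus three rational points, so that $P_U(z)=(1-z)^2$. Only the classes with $a(G_s)=0$ contribute. They can be read off from \cite{Ch}:
\[
\renewcommand{\arraystretch}{1.35}
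\begin{array}{c|c|c}
G_s&\text{number of classes}&L(G_s,U)\\\hline
G_2&1&(q-1)(q^5-1)^2/\big((q+1)(q^6-1)\big)\\
\mathrm{SL}_3&1&(q-1)(q^2-1)/(q^2+q+1)\\
\mathrm{SO}_4^+&1&(q-1)^2/(q+1)^2\\
\mathrm{GU}_2&q-1&-4(q-1)/(q+1)^2\\
\text{torus of order }(q+1)^2&(q-1)(q-3)/12&16/(q+1)^2\\
\text{torus of order }q^2+q+1&(q-1)(q+2)/6&9/(q^2+q+1)\\
\text{torus of order }q^2-q+1&q(q-1)/6&1/(q^2-q+1)
\end{array}
\]
The denominators cancel and $\Sigma(G_2,U)=q^4-2q^3+2q^2-q$. Subtracting $1$ gives the value of $N(G_2,U)$ stated in the introduction.
\end{exmp}

\begin{thebibliography}{99}
\bibitem{Be} K. Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. 301 (1995).
\bibitem{BT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I}, Invent. Math. 12 (1971).
\bibitem{BK} M. Borovoi and T. Kaletha, \emph{Galois cohomology of reductive groups over global fields}, preprint, 2023.
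\bibitem{Br} K. S. Brown, \emph{Complete Euler characteristics and fixed-point theory}, J. Pure Appl. Algebra 24 (1982).
\bibitem{Ca} R. W. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem{Ch} B. Chang, \emph{The conjugate classes of Chevalley groups of type $(G_2)$}, J. Algebra 9 (1968).
\bibitem{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986).
\bibitem{De} P. Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque 369 (2015).
\bibitem{DF} P. Deligne and Y. Z. Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. 178 (2013).
\bibitem{Dr} V. G. Drinfeld, \emph{Number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).
\bibitem{Dw} B. Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. 82 (1960).
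\bibitem{Fl} Y. Z. Flicker, \emph{Counting rank two local systems with at most one, unipotent, monodromy}, Amer. J. Math. 137 (2015).
\bibitem{Fu} T. Fukayama, \emph{The number of cuspidal representations over a function field and its behavior under base changes}, preprint.
\bibitem{GL} D. Gaitsgory and J. Lurie, \emph{Weil's conjecture for function fields}, preprint, 2014; Volume I, Ann. of Math. Studies 199, 2019.
\bibitem{Gi} P. Gille, \emph{Unipotent subgroups of reductive groups in characteristic $p>0$}, Duke Math. J. 114 (2002).
\bibitem{Gra} D. Grayson, \emph{Finite generation of $K$-groups of a curve over a finite field (after Daniel Quillen)}, Lecture Notes in Math. 966, 1982.
\bibitem{Gr1} B. H. Gross, \emph{On the motive of a reductive group}, Invent. Math. 130 (1997).
\bibitem{Gr2} B. H. Gross, \emph{Irreducible cuspidal representations with prescribed local behavior}, Amer. J. Math. 133 (2011).
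\bibitem{GP} B. H. Gross and D. Pollack, \emph{On the Euler characteristic of the discrete spectrum}, J. Number Theory 110 (2005).
\bibitem{Ha1} G. Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. 7 (1969).
\bibitem{Ha2} G. Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen. III}, J. Reine Angew. Math. 274/275 (1975).
\bibitem{Ha3} G. Harder, \emph{Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. 42 (1977).
\bibitem{KP} T. Kaletha and G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.
\bibitem{Ko1} R. E. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem{Ko2} R. E. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
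\bibitem{Mo} J. M. M\o ller, \emph{Equivariant Euler characteristics of unitary buildings}, arXiv preprint, 2017.
\bibitem{Ro} Z. Rosengarten, \emph{Tamagawa numbers and other invariants of pseudoreductive groups over global function fields}, Algebra Number Theory 15 (2021).
\bibitem{Se1} J.-P. Serre, \emph{Cohomologie des groupes discrets}, Ann. of Math. Studies 70, 1971.
\bibitem{Se2} J.-P. Serre, \emph{Compl\`ete r\'eductibilit\'e}, S\'eminaire Bourbaki, Exp. 932, Ast\'erisque 299 (2005).
\bibitem{So} L. Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. 22 (1963).
\bibitem{St1} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).
\bibitem{St2} R. Steinberg, \emph{On a theorem of Pittie}, Topology 14 (1975).
\bibitem{Th} N. Q. Thang, \emph{On Galois cohomology and weak approximation of connected reductive groups over fields of positive characteristic}, Proc. Japan Acad. Ser. A 87 (2011).
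\bibitem{Yu1} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).
\bibitem{Yu2} H. Yu, \emph{Number of cuspidal automorphic representations and Hitchin's moduli spaces}, preprint, 2021.
\end{thebibliography}

\end{document}
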